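\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\AA{\mathbb A}
\def\A{\mathcal A}
\def\V{\mathcal V}
\def\bd{\mathbf d}
\def\bG{\mathbf G}
\def\bH{\mathbf H}
\def\bS{\mathbf S}
\def\m{\mathfrak m}
\def\fc{\mathfrak c}
\def\fg{\mathfrak g}
\def\s{\sigma}
\def\D{\Delta}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}

\title[Restriction, induction and tensor products]
{On restriction, induction and tensor products of unitarizable representations of classical $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{classical $p$-adic groups, unitarizability, Arthur packets, cuspidal lines, direct integrals}
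\subjclass[2020]{Primary: 22E50}

\begin{document}

\begin{abstract}
Consider the series of symplectic, or of split odd orthogonal, groups over a $p$-adic field. We prove that the class of representations of Arthur type is stable under unitary restriction and induction along the standard embeddings of the series, and under tensor products. Each operation produces a single Arthur $SL(2)$-type, which we compute. This confirms a prediction of Clozel for these operations, for all Arthur packets and all $p$, without the Ramanujan conjecture. The main step is local. It shows that the restriction of an arbitrary irreducible unitarizable representation is tempered along all the cuspidal lines which do not occur in that representation.
\end{abstract}

\maketitle

\section{Introduction}

For general linear groups over a $p$-adic field $F$ one knows the irreducible unitary representations, and also how they behave under the basic operations. We begin with this case, since it shows what to look for in the case of classical groups.

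By \cite{T1}, an irreducible unitarizable representation of $GL(n,F)$ is a product of Speh representations $u(\delta,b)$ and of complementary series built from them. The numbers $b$ define a partition of $n$, called the $SL(2)$-type. Clozel \cite{Cl} observed that Arthur's conjectures, combined with the Burger--Sarnak principle \cite{BS}, have a strong local consequence. If one restricts, induces or tensors representations of Arthur type, then the result should decompose into representations of Arthur type. Moreover, these should all have the same $SL(2)$-type, depending only on the types with which one started. Clozel dealt mainly with unramified representations. For $GL(n,F)$, Venkatesh \cite{V} computed the effect on the $SL(2)$-type of tensor products, and of restriction to and induction from Levi subgroups (see also \cite{LR}). He could rely on the classification of the unitary dual and on the mirabolic subgroup.

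The unitary duals of classical groups are much more complicated. Tadi\'c \cite{T4} proposed to study them one cuspidal line at a time, using the Jantzen decomposition \cite{J}. Since then, Atobe and M\'inguez \cite{AM} have proved that a representation of good parity is unitarizable exactly when it lies in an Arthur packet (for work beyond good parity see \cite{LLW} and \cite{Lo}). Thus the Arthur packets form the core of the unitary dual, and they are surrounded by many other unitarizable representations. This leads to the following

\medskip
\noindent{\bf Stability question:} {\it Can restriction, induction or tensor product lead out of the Arthur packets? If not, what do they do to the $SL(2)$-type?}
\medskip

Let $S_n$ denote either $Sp(2n,F)$ or split $SO(2n+1,F)$, and put $N=N_n=2n+1$ or $2n$ respectively. An Arthur parameter $\psi$ of $S_n$ is an $N$-dimensional representation of $W_F\times SL(2,\C)\times SL(2,\C)$, bounded on $W_F$, with values in the dual group. Its restriction to the second $SL(2,\C)$ defines a partition $\bd$ of $N$, the \emph{type} of $\psi$. Denote by
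$$\A(\bd)$$
the union of the Arthur packets $\Pi_\psi$ of type $\bd$. List the numbers $\frac{b-1}2,\frac{b-3}2,\dots,-\frac{b-1}2$ for all the parts $b$ of $\bd$, and let $e(\bd)\in\R^n$ consist of the $n$ largest of them, in decreasing order. It determines $\bd$. Put $\varrho=(\frac{N-1}2,\frac{N-3}2,\dots)\in\R^n$. The \emph{support} of a unitary representation is the set of the irreducible representations weakly contained in it.

\begin{theorem}\label{main}
Let $\pi\in\A(\bd)$ and $c\ge1$.
\begin{enumerate}
\item If $\pi$ is a representation of $S_{n+c}$, then the support of $\pi|_{S_n}$ is contained in $\A(\bd'')$, where $\bd''$ consists of the numbers $b-2c$ for the parts $b>2c+1$ of $\bd$, completed by parts equal to $1$.
\item If $\pi$ is a representation of $S_n$, then the support of $\Ind_{S_n}^{S_{n+c}}\pi$ is contained in $\A(\bd'')$, where $\bd''$ is given by the same rule.
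\item If $\pi$ and $\pi'\in\A(\bd')$ are representations of $S_n$, then the support of $\pi\otimes\pi'$ is contained in $\A(\bd'')$, where $e(\bd'')$ is the point of the cone $x_1\ge\dots\ge x_n\ge0$ nearest to $e(\bd)+e(\bd')-\varrho$.
\end{enumerate}
\end{theorem}

There is no condition on the type, on the ramification, or on $p$. In particular, the theorem covers types such as $(5,3,1)$, which do not occur for cohomological automorphic representations.

Clozel's global argument alone does not give the theorem. Even with Arthur's classification \cite{Ar} at hand, it leaves room for complementary series. To remove them in that way one would need the Ramanujan conjecture for general linear groups (compare \cite{HLL}). Bounds for matrix coefficients do not remove them either, because their small exponents can hide behind the larger exponents of other representations in the support. We separate the two kinds of exponents by their cuspidal lines.

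For an irreducible representation $\pi$, let $X(\pi)$ be the smallest set of cuspidal representations of general linear groups which contains those from the cuspidal support of $\pi$, and which is stable under contragredients and under twists by $|\det|^{\pm1}$.

\begin{theorem}\label{local}
Let $\pi$ be any irreducible unitarizable representation of $S_{n+c}$ (resp.\ of $S_{n-c}$). For almost all $\s$ in the direct integral decomposition of $\pi|_{S_n}$ (resp.\ of $\Ind_{S_{n-c}}^{S_n}\pi$), the Jantzen component of $\s$ outside $X(\pi)$ is tempered.
\end{theorem}

The conclusion means that all the segments in the Langlands parameter of $\s$ lie in $X(\pi)$ (see \cite{J} or section 8 of \cite{T4}), and we prove it in this form. The idea is as follows. Elements of the Bernstein center of $GL(m,F)$, acting on the Jacquet modules, remove the lines of $\pi$. After that, Casselman's asymptotics force certain matrix coefficients to vanish. If a non-tempered exponent survived in the decomposition, then the largest one would give a real eigenvalue, by Hermitian symmetry. A moment problem on the real line shows that such an eigenvalue cannot cancel out.

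For tensor products we need one more ingredient. It is a necessary condition for unitarizability, which bounds an exponent of a Jacquet module in terms of the wave front set of the corresponding subquotient (Proposition \ref{ineq}).

Several ideas that we use are not ours. The comparison of two places of a number field is Clozel's, and the restriction principle is due to Burger and Sarnak. The characters of congruence subgroups in section \ref{sec-ineq} come from Howe and from M\oe glin and Waldspurger \cite{MW1}, and Proposition \ref{ineq} is in the spirit of Bernstein's unitarity criterion for $GL(n)$ in \cite{Be}. The realization of induction as a restriction is familiar from the work on the Gan--Gross--Prasad conjectures. The non-tempered conjecture of \cite{GGP}, for which see also \cite{CCW}, concerns smooth quotients and the $L$-packets inside Arthur packets. Our results concern the Hilbert space decomposition and all the members of a packet.

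Theorem \ref{local} and Proposition \ref{ineq} do not depend on \cite{Ar}. Theorem \ref{main} does, and it shares the standing hypotheses of that book, which are discussed in \cite{AG}.

The second section fixes the notation, and the third describes a part of the Jacquet module of a Langlands quotient. The fourth section contains the key proposition, from which we get Theorem \ref{local} in the fifth. The sixth and the seventh sections deal with tensor products. In the eighth section we compute the type in the unramified case, and the ninth supplies the global input. Theorem \ref{main} is proved in the tenth section. The last section says what remains open.

\section{Notation and preliminaries}

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. We use $\times$, $\rtimes$, $\nu=|\det|_F$ and $\mu^*$ as in \cite{T4}. To a segment $\D$ of cuspidal representations are attached the essentially square integrable representation $\delta(\D)$ and the Zelevinsky representation $\mathfrak s(\D)$. The exponent of the central point of $\D$ is $\fc(\D)$. The degree of a representation of $GL(m)=GL(m,F)$ is $m$, and $\deg\D=\deg\delta(\D)$. A cuspidal representation $\rho$ is a \emph{factor} of $\pi$ if it lies in the support of some $\tau$ with $\tau\otimes\pi_0\le\mu^*(\pi)$. We call $\pi$ \emph{half-integral} if the exponents of all its factors are in $\frac12\Z$.

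The space defining $S_n$ is $V_n$, and $V_{n+c}$ is the sum of $V_n$ and $c$ hyperbolic planes. Let $P_m=M_mU_m$ be the standard parabolic subgroup with $M_m=GL(m)\times S_{n-m}$. Its modulus character is $\delta_m=\nu^{N-m}$. The normalized Jacquet functor is $s_{(m)}$, and $\bar v$ is the image of a vector $v$ in the Jacquet module. Put $a_m=\varpi I_m\in GL(m)$. For an irreducible representation $\tau$ of $GL(m)$ with central character $\omega_\tau$, put
$$g(\tau)=\log_q|\omega_\tau(\varpi)|.$$
If $\tau\otimes\pi_0\le\mu^*(\pi)$ and $\pi$ is tempered, then $g(\tau)\le0$.

We use the following standard facts (\cite{Cas}, \cite{BD}).

\begin{itemize}
\item[(J1)] Let $K$ be a compact open subgroup with an Iwahori factorization, $e_K$ its idempotent, and $T=\delta_m(a_m)^{-1/2}e_Ka_me_K$. Then $T^j=\delta_m(a_m)^{-j/2}e_Ka_m^je_K$. For admissible $\pi$, the map $\pi^K\to s_{(m)}(\pi)^{K\cap M_m}$ is onto, it carries $T$ to $a_m$, and its kernel is the generalized kernel of $T$. The same holds for the eigenspace of a character of $K$ which is trivial on the two unipotent factors.
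\item[(J2)] Let $\pi$ be admissible and unitarizable, and $v'\in\pi$. There is a linear form $B$ on $s_{(m)}(\pi)$ such that for each $v$ we have $\delta_m(a_m)^{-j/2}\langle\pi(a_m^j)v,v'\rangle=B(a_m^j\bar v)$ for large $j$.
\item[(J3)] For irreducible $\s$, the dimension of $\s^K$ and the length of $s_{(m)}(\s)$ are bounded independently of $\s$. The cuspidal supports of the unitarizable representations in one Bernstein component stay in a compact set.
\end{itemize}

Let $\rho$ be cuspidal. Identify its inertial class with $\C^\times$ by a coordinate $t$. We define an element $f_\rho$ of the Bernstein center of $GL(m)$, for each $m$, by its value $\prod(t(\rho')-t(\rho))$ on a cuspidal support. The product is over the members $\rho'$ of the support which are inertially equivalent to $\rho$. Thus $f_\rho$ vanishes exactly on the supports containing $\rho$. It annihilates $\tau\times V$ whenever $\tau$ is irreducible with $\rho$ in its support and $V$ is smooth. For a set $X$ of cuspidal representations, $\Phi_X$ denotes the set of finite products of the $f_\rho$ with $\rho\in X$.

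We call $X$ \emph{saturated} if it is a finite union of sets $\{\nu^j\rho;j\in\Z\}$, and if it is stable under contragredients and complex conjugation. For unitarizable $\pi$ the set $X(\pi)$ is saturated, since $\bar\pi\cong\tilde\pi$.

Finally we list what we need about Arthur packets. For an irreducible representation $\theta$ of $W_F\times SL(2,\C)\times SL(2,\C)$, bounded on $W_F$, let $u(\theta)$ be the corresponding Speh representation.

\begin{itemize}
\item[(A1)] If $\psi=\psi_0\oplus\bigoplus_i(\theta_i\oplus\tilde\theta_i)$, then $\Pi_\psi$ consists of the irreducible constituents of the representations $u(\theta_1)\times\dots\times u(\theta_r)\rtimes\pi_0$, $\pi_0\in\Pi_{\psi_0}$. The set $\A(1,\dots,1)$ is the tempered dual (\cite{Ar}, 1.5 and 2.4).
\item[(A2)] The extended cuspidal support of $\pi\in\Pi_\psi$ is the representation $w\mapsto\psi(w,d_w,d_w)$ of $W_F$, where $d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2})$ (\cite{M2}, 4.1). Hence each factor of $\pi$ occurs in this representation, $\pi$ is half-integral, and the restriction of $\psi$ to the inertia group depends only on the Bernstein component of $\pi$.
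\item[(A3)] $\Pi_\psi$ contains an unramified representation if and only if $\psi$ is trivial on the inertia group and on the first $SL(2,\C)$ (\cite{Ta1}, Lemma 4.1.1). The Satake parameter of that representation has real part $e(\bd)$, where $\bd$ is the type of $\psi$.
\item[(A4)] If $\psi$ is a multiplicity free sum of self-dual representations of the same sign as $\psi$, and is trivial on the first $SL(2,\C)$, then every character of the component group $\mathcal S_\psi$ is attached to a member of $\Pi_\psi$. Indeed, this packet is the Aubert dual of a discrete $L$-packet (\cite{M1}; \cite{Ar}, 7.1; \cite{AG}).
\end{itemize}

\section{On the Jacquet modules of a Langlands quotient}

Fix a saturated set $X$. Let $\s=L(\m;\s_t)$ be an irreducible representation of $S_n$, where $\s_t$ is tempered and $\m$ is a multiset of segments with $\fc(\D)>0$. Each segment is either contained in $X$ or disjoint from it. Put
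$$\kappa(\s)=\sum_{\D\in\m,\ \D\cap X=\emptyset}\deg(\D)\,\fc(\D).$$
So $\kappa(\s)=0$ says that all the segments of $\m$ lie in $X$.

We call an irreducible $\tau$ \emph{free} (for $\s$) if its support is disjoint from $X$ and $\tau\otimes\s'\le\mu^*(\s)$ for some $\s'$. For $\eta>0$ let $\m_\eta$ consist of those $\D\in\m$ which are disjoint from $X$ and satisfy $\fc(\D)\ge\eta$. Let $\Sigma_\eta$ be the cuspidal support of $\prod_{\D\in\m_\eta}\delta(\tilde\D)$, and $m_\eta$ its degree.

\begin{lemma}\label{jac}
\begin{enumerate}
\item There is a free $\tau$ with support $\Sigma_\eta$. It satisfies $g(\tau)\ge\kappa(\s)-n\eta$.
\item Every free $\tau$ satisfies $g(\tau)\le\kappa(\s)$. If $g(\tau)>\kappa(\s)-\eta$, then $\deg\tau\ge m_\eta$.
\item Let $\tau$ be free, $g(\tau)>\kappa(\s)-\eta$ and $\deg\tau=m_\eta=m\ge1$. Then $\tau$ has support $\Sigma_\eta$, and $a_m$ acts by a scalar on the summand of $s_{(m)}(\s)$ on which $GL(m)$ has this support. If $\s$ is unitarizable, the scalar is real.
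\end{enumerate}
\end{lemma}

\begin{proof}
We have $\s\hookrightarrow\delta(\tilde\D_1)\times\dots\times\delta(\tilde\D_r)\rtimes\s_t$, where $\fc(\D_1)\ge\dots\ge\fc(\D_r)$. A segment in $X$ is not linked to a segment outside $X$, so we can move the segments of $\m_\eta$ to the front. Frobenius reciprocity gives (1), since $g(\delta(\tilde\D))=\deg(\D)\fc(\D)$.

Now apply the formula of \cite{T3} to the standard module of $\s$. A segment $\D=[\nu^x\rho,\nu^y\rho]$, with $\rho$ unitarizable, contributes to $\tau$ a term
$$\delta([\nu^{-s}\tilde\rho,\nu^{-x}\tilde\rho])\times\delta([\nu^{t+1}\rho,\nu^y\rho]),\qquad x-1\le s\le t\le y.$$
The value of $g$ on this term is
$$\deg(\D)\fc(\D)-\deg(\rho)\Big(\sum_{s<i\le y}i+\sum_{t<i\le y}i\Big),$$
where $i$ runs over $x+\Z$. Each non-empty sum here is at least $\fc(\D)$. For free $\tau$ the segments in $X$ contribute nothing, and the contribution of $\s_t$ has $g\le0$. This gives $g(\tau)\le\kappa(\s)$. If $g(\tau)>\kappa(\s)-\eta$, then each $\D\in\m_\eta$ must contribute the whole of $\delta(\tilde\D)$. This proves (2).

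If in addition $\deg\tau=m_\eta$, nothing else can contribute. So $\tau$ has support $\Sigma_\eta$, and this support occurs in only one graded piece of the filtration given by the Geometric lemma. On that piece $GL(m)$ acts through $\prod_{\D\in\m_\eta}\delta(\tilde\D)$, so $a_m$ acts by a scalar. Finally $\tilde\s=L(\m;\tilde\s_t)$ and $\bar\s=L(\bar\m;\bar\s_t)$. For unitarizable $\s$ we get $\bar\m=\m$. Hence $\Sigma_\eta$ is stable under complex conjugation, and the scalar is real.
\end{proof}

\section{Key proposition}

\begin{proposition}\label{key}
Let $U$ be a unitary representation of $S_n$, and $\V$ a dense invariant subspace of countable dimension consisting of smooth vectors. Let $X$ be saturated. Suppose that for each $1\le m\le n$ there is $f\in\Phi_X$ with the following property: if $v,v'\in\V$ and $\bar v\in f\cdot s_{(m)}(\V)$, then
\begin{equation}\label{coef}
\delta_m(a_m)^{-j/2}\langle U(a_m^j)v,v'\rangle
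\end{equation}
grows at most polynomially as $j\to+\infty$. Then $\kappa(\s)=0$ for almost all $\s$ in the decomposition of $U$.
\end{proposition}

\begin{proof}
There are countably many Bernstein components, so we may assume that $\V$ lies in one of them. Write $U=\int^\oplus U_\s\,d\mu(\s)$, where $U_\s$ is a non-zero multiple of $\s$. The Hecke algebra and $\V$ have countable dimension. Therefore, for almost all $\s$, evaluation $v\mapsto v_\s$ is an equivariant map from $\V$ to the smooth vectors of $U_\s$, with dense image. In particular $\s$ is a quotient of $\V$ through this map.

By (J3), only finitely many $\rho\in X$ are factors of the representations $\s$ which occur. So some $f_0\in\Phi_X$ annihilates, for all these $\s$ and all $m$, the summands of $s_{(m)}(\s)$ whose $GL(m)$-support meets $X$. Each element of $\Phi_X$ is invertible on the other summands.

{\it Choice of the parabolic subgroup.}
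Let $\kappa_m(\s)$ be the maximum of $g(\tau)$ over the free $\tau$ of degree $m$. It is $-\infty$ if there are none, and $\kappa_0=0$. This function is measurable, since (J1) expresses it by the growth of $\|T^jv_\s\|$ for the vectors $v$ with $\bar v\in f_0\cdot s_{(m)}(\V)$. Let $R_m$ be its essential supremum. By Lemma \ref{jac}, $R=\max_mR_m$ is the essential supremum of $\kappa$, and it is finite by (J3).

Suppose $R>0$. Let $m$ be minimal with $R_m=R$, and put
$$R'=\max_{i<m}R_i,\qquad \eta=\frac{R-R'}{n+1}.$$
Discarding a null set, we may assume $\kappa_i(\s)\le R_i$ for all $i$ and $\s$.

Let $\tau$ be free of degree $m$ with $g(\tau)>R-\eta$. Then $m_\eta\le m$ by Lemma \ref{jac}(2). The representation from Lemma \ref{jac}(1) has $g\ge\kappa(\s)-n\eta>R'$, so $m_\eta\ge m$. Thus Lemma \ref{jac}(3) applies. We conclude that on the part of $s_{(m)}(\s)$ with support disjoint from $X$, the element $a_m$ has at most one eigenvalue $z_\s$ of absolute value greater than $q^{R-\eta}$. This eigenvalue is real, and $a_m$ is a scalar on its generalized eigenspace.

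Put $r=q^{R-\eta/2}>1$. Let $A$ be the set of those $\s$ for which $z_\s$ exists and $|z_\s|>r$. Then $\mu(A)>0$.

{\it A moment problem.}
Take $v_0\in\V$, and choose $v\in\V$ with $\bar v=ff_0\bar v_0$. Choose $K$ as in (J1) fixing $v$. The space spanned by the vectors $T^jv_\s$ has dimension at most some $d$ independent of $\s$, by (J3). By (J1), the non-zero eigenvalues of $T$ on it are among the numbers $\omega_\tau(\varpi)$ with $\tau$ free.

Write $v_\s=w_\s+w'_\s$, where $w_\s$ is the component for the eigenvalue $z_\s$ if $\s\in A$, and $w_\s=0$ otherwise. Then $Tw_\s=z_\s w_\s$. The norm of $T$ is bounded independently of $\s$. For $\s\in A$ the other eigenvalues have absolute value at most $q^{R-\eta}$, so they are uniformly separated from $z_\s$. Putting $T$ in triangular form, we get
$$\|w_\s\|\le C\|v_\s\|,\qquad \|T^jw'_\s\|\le C(1+j)^dr^j\|v_\s\|,$$
with $C$ independent of $\s$ and $j$. The field $w_\s$ is measurable, being given by a contour integral of the resolvent. So it defines a vector $w\in U^K$.

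For $v'\in\V^K$ the expression \eqref{coef} equals $\langle T^jv,v'\rangle$, and it grows at most polynomially. Hence
$$\int_Az_\s^j\,\langle w_\s,v'_\s\rangle\,d\mu(\s)=O\big((1+j)^dr^j\big).$$
The left hand side is the $j$-th moment of a compactly supported complex measure on $\R$, carried by $\{|t|>r\}$. By the estimate, the Cauchy transform of this measure extends holomorphically to $\{|z|>r\}$. The Stieltjes inversion formula shows that the measure is zero. Its total mass is $\langle w,v'\rangle$. Since $\V^K$ is dense in $U^K$, we get $w=0$.

Let $v_0$ run over a basis of $\V$. For almost all $\s\in A$, we find that the image of $s_{(m)}(\V)$ in $s_{(m)}(U_\s)$ has no component with support $\Sigma_\eta$, because $ff_0$ is invertible on that component. This is impossible, since $\s$ is a quotient of $\V$ and the Jacquet functor is exact. Therefore $R=0$.
\end{proof}

\section{The case of restriction and induction}

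We first reduce induction to restriction.

\begin{lemma}\label{indres}
Let $\pi$ be a unitary representation of $S_n$, and $\tau$ an irreducible unitarizable cuspidal representation of $GL(2c)$. The restriction of $\tau\rtimes\pi$ from $S_{n+2c}$ to $S_{n+c}$ is a multiple of $\Ind_{S_n}^{S_{n+c}}\pi$.
\end{lemma}

\begin{proof}
Write $V_{n+2c}=V_{n+c}\oplus V'$, where $\dim V'=2c$. The isotropic subspaces $W$ of dimension $2c$ which project isomorphically onto $V'$ form a dense Zariski open subset of the isotropic Grassmannian. Its complement therefore has measure zero. These subspaces are the graphs of the embeddings $V'\to V_{n+c}$ which change the sign of the form. By Witt's theorem they make up one orbit of $S_{n+c}$, with stabilizer $S_n$. The stabilizer acts trivially on $W$, and in the standard way on $W^\perp/W\cong V_n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
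Let $\pi$ be a representation of $S_{n+c}$. Let $\V$ be its space of smooth vectors, regarded as a representation of $S_n$. For $m\le n$, the parabolic subgroups $P_m$ of $S_n$ and of $S_{n+c}$ have the same factor $GL(m)$, and the first unipotent radical is contained in the second. This gives a $GL(m)$-equivariant map
$$s_{(m)}(\V)\longrightarrow\nu^c\otimes s_{(m)}(\pi),$$
where the Jacquet module on the right is taken for $S_{n+c}$. The right hand side has finite length, and its $GL(m)$-supports lie in $X(\pi)$. So some $f\in\Phi_{X(\pi)}$ annihilates it. If $\bar v\in f\cdot s_{(m)}(\V)$, then $v$ has image zero in $s_{(m)}(\pi)$, and by (J2) the expression \eqref{coef} vanishes for large $j$. Proposition \ref{key} gives the claim for restriction.

For induction, apply this to the finitely many constituents of $\tau\rtimes\pi$ and use Lemma \ref{indres}. For almost all $\s$, the segments of $\s$ lie in the union of $X(\pi)$ and the lines of $\tau$ and $\tilde\tau$. It remains to use two choices of $\tau$ for which these lines are disjoint.
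\end{proof}

\section{An inequality for unitarizable representations}\label{sec-ineq}

Let $\tau$ be an irreducible representation of $GL(m)$. There is a unique maximal nilpotent orbit in its local character expansion. Denote the corresponding partition of $m$ by $\lambda=(\lambda_1,\dots,\lambda_\ell)$. Its transpose consists of the lengths of the segments in the Zelevinsky parameter of $\tau$, the length of a segment in the line of $\rho$ being taken $\deg\rho$ times (\cite{MW1}, II.2; see \cite{Va} for $p=2$). In particular
$$\ell=\ell(\tau)$$
is the greatest length of such a segment. Let $o(\lambda)$ be the number of odd parts of $\lambda$.

\begin{proposition}\label{ineq}
Let $\pi$ be an irreducible unitarizable representation of $S_n$, and $\tau\otimes\pi_0\le s_{(m)}(\pi)$. Then
$$2g(\tau)\le\ell\dim V_{n-m}+\sum_{i,j}\min(\lambda_i,\lambda_j)\pm o(\lambda),$$
with the sign $+$ for the symplectic and $-$ for the orthogonal groups.
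\end{proposition}

\begin{proof}
Put $a=a_m$. Write the Lie algebra of $S_n$ as $\fg=\bigoplus_{|i|\le2}\fg_i$, where $a$ acts on $\fg_i$ by $\varpi^i$. Then $\fg_1=F^m\otimes V_{n-m}$, while $\fg_2$ is $\mathrm{Sym}^2F^m$ in the symplectic and $\bigwedge^2F^m$ in the orthogonal case. Let $\xi\in\mathfrak{gl}(m)\subset\fg_0$ be nilpotent of type $\lambda$, and let $r_i$ be the rank of $\mathrm{ad}\,\xi$ on $\fg_{\pm i}$. Counting Jordan blocks, we see that the right hand side of the inequality is
\begin{equation}\label{ker}
(\dim\fg_1-r_1)+2(\dim\fg_2-r_2).
\end{equation}

Fix a non-trivial character $\psi_F$ of $F$ and a non-degenerate invariant form $B$ on $\fg$. Fix a lattice $\Lambda=\bigoplus\Lambda_i$ which is a Lie subring and is compatible with the two factors of $M_m$. Let $\Lambda^\perp$ be its dual for $\psi_F\circ B$. For large $r$, the set $K_r=\exp(\varpi^r\Lambda)$ is a group with an Iwahori factorization. After scaling $\xi$ once and for all,
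$$\chi_r(\exp Z)=\psi_F\big(\varpi^{-2r}B(\xi,Z)\big)$$
is a character of $K_r$. It is trivial on the two unipotent factors and on $K_r\cap S_{n-m}$.

For large $r$, the restriction of $\chi_r$ to $K_r\cap GL(m)$ occurs in $\tau$. Indeed, the local character expansion expresses its multiplicity by the volumes of the intersections of the nilpotent orbits with a small neighborhood of $\xi$. By maximality, only the orbit of $\xi$ contributes, and its contribution is not zero. Let $e_r$ be the orthogonal projection onto the $\chi_r$-eigenspace of $\pi$. By (J1),
\begin{equation}\label{low}
q^{jg(\tau)}\,\delta_m(a)^{j/2}\le\|e_r\pi(a^j)e_r\|\qquad(j\ge0).
\end{equation}

Fix $j$, and take $r$ large compared with $j$. Let $v=e_rv$ and $w=\pi(a^j)v$. Then $w$ is fixed by $y=\exp Y$ for all
$$Y\in\varpi^{r-j}\Lambda_{-1}+\varpi^{r-2j}\Lambda_{-2}.$$
Such a $y$ normalizes $K_r$, and
$$\chi_r(y^{-1}\exp(Z)y)=\chi_r(\exp Z)\,\psi_F\big(-\varpi^{-2r}B([\xi,Y],Z)\big).$$
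The higher commutators do not contribute, since they lie in $\varpi^{3r-4j-r_0}\Lambda$ for a constant $r_0$. So the conjugates of $\chi_r$ which we obtain correspond to the classes of $[\xi,Y]$ modulo $\varpi^r\Lambda^\perp$. There are at least $C^{-1}q^{j(r_1+2r_2)}$ of them, with $C$ independent of $j$ and $r$.

The projections of $w$ to the eigenspaces of these characters are mutually orthogonal. They all have the same norm, because $w$ is fixed by each $y$. Hence
$$\|e_rw\|^2\le Cq^{-j(r_1+2r_2)}\|v\|^2.$$
Combine this with \eqref{low} and with $\delta_m(a)=q^{-\dim\fg_1-2\dim\fg_2}$. Letting $j\to\infty$, we see that $2g(\tau)$ is at most \eqref{ker}.
\end{proof}

\begin{corollary}\label{sum}
Let $\pi,\pi'$ be representations of $S_n$ of Arthur type. Let $\tau\otimes\pi_0\le s_{(m)}(\pi)$ and $\tau'\otimes\pi_0'\le s_{(m)}(\pi')$. If $\ell(\tau)+\ell(\tau')\le m$, then
$$2g(\tau)+2g(\tau')\le m(N-m).$$
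\end{corollary}

\begin{proof}
We have $\sum_{i,j}\min(\lambda_i,\lambda_j)=\ell m-\sum_{i<j}|\lambda_i-\lambda_j|$. In the symplectic case the proposition gives $2g(\tau)\le\ell(N-m)$, and the claim follows. In the orthogonal case it gives
\begin{equation}\label{slack}
2g(\tau)\le\ell(N-m)-s(\lambda),\qquad s(\lambda)=\sum_{i<j}|\lambda_i-\lambda_j|+o(\lambda)-\ell.
\end{equation}
Here $s(\lambda)\ge0$, unless all the parts of $\lambda$ are equal and even, in which case $s(\lambda)=-\ell$.

We first show that $2g(\tau)\le\ell(N-m)$ also for $\lambda=(2,\dots,2)$. Suppose $m=2$. By \eqref{slack} and (A2), we only need to exclude $2g(\tau)=N-1$. In that case $g(\tau)\notin\Z$. So the support of $\tau$ consists of two characters, with exponents $-x_1$ and $-x_2$ which are not congruent modulo $\Z$, and $x_1+x_2=g(\tau)$. By (A2) they come from different irreducible summands of the Arthur parameter, of dimensions at least $2|x_i|+1$. This gives $N\ge2g(\tau)+2=N+1$, which is absurd.

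Now let $m=2\ell$ be arbitrary. All the Zelevinsky segments of $\tau$ have length $\ell$. Let $\tau_1$ be the generic representation of $GL(2)$ supported on their beginnings. By the description of the highest derivative (\cite{Z}, 8.1, applied to $\tilde\tau$), $\tau_1$ is the first factor of a subquotient of a Jacquet module of $\tau$, and so of $s_{(2)}(\pi)$. Therefore
$$2g(\tau)=2\ell g(\tau_1)-2\ell(\ell-1)\le\ell(N-2)-2\ell(\ell-1)=\ell(N-m).$$

Let $\lambda'$ and $\ell'$ belong to $\tau'$. If $\ell+\ell'<m$, then \eqref{slack} gives $2g(\tau)+2g(\tau')\le(m-1)(N-m)+m$. This suffices, since $m\le N-m$.

Let $\ell+\ell'=m$. By symmetry, the only remaining case is that the parts of $\lambda$ are equal, even and at least $4$. Then $\ell'\ge3\ell$ and $\sum(\lambda_i'-1)=\ell$. So $\lambda'$ has $u\ge\ell'-\ell\ge2$ parts equal to $1$, and
$$s(\lambda')\ge u\ell+u-\ell'\ge(u-1)\ell\ge\ell=-s(\lambda).$$
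Now \eqref{slack} gives the claim.
\end{proof}

\section{The case of tensor products}

\begin{lemma}\label{gl}
Let $\tau,\tau'$ be irreducible representations of $GL(m)$ with $\ell(\tau)+\ell(\tau')>m$. Let $Y$ be the set of the representations $\nu^{i/2}\chi\rho$, where $i\in\Z$, $\chi$ is a character of $GL(1)$ in the support of one of $\tau,\tau'$, and $\rho$ is in the support of the other. Then some element of $\Phi_Y$ annihilates the representation $\tau\otimes\tau'$ of the diagonal $GL(m)$.
\end{lemma}

\begin{proof}
We may assume $\ell=\ell(\tau)>m/2$. Then a longest segment of $\tau$ consists of characters. So $\tau$ is a subquotient of $(\chi_1\circ\det)\times\tau_1$, where $\tau_1$ is irreducible of degree $j=m-\ell<\ell(\tau')$. Here $\chi_1$ is a twist by $\nu^{i/2}$ of a character in the support of $\tau$.

Let $\mathcal S$ be the space of locally constant compactly supported functions on the row vectors $F^m$. The functions supported on linearly independent $j$-tuples form a subrepresentation of $\mathcal S^{\otimes j}$. It is parabolically induced from the trivial representation of $GL(\ell)$ and the regular representation of $GL(j)$. Hence $\tau$ is a subquotient of $\mathcal S^{\otimes j}$, up to a twist by $\chi_1$ and a half-integral power of $\nu$. It is enough to study $\mathcal S^{\otimes j}\otimes\tau'$.

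For a smooth representation $V$, the representation $\mathcal S\otimes V$ is glued from $V$ and from the compact induction of the restriction of $V$ to the mirabolic subgroup. By the Bernstein--Zelevinsky filtration (\cite{BZ}, 3.5), the second piece is glued from representations $\nu^{e_i}V^{(i)}\times\Gamma_i$. Here $e_i\in\frac12\Z$, $V^{(i)}$ is the $i$-th derivative, and $\Gamma_i$ is a twist of the Gelfand--Graev representation of $GL(i)$.

Let $V=\mathfrak s(\D)\times V_1$ with $V_1$ smooth. By the Leibniz rule, $V^{(i)}$ is glued from representations $\mathfrak s(\D)\times V_2$ and $\mathfrak s(\D^-)\times V_2$, where $\D^-$ is $\D$ without its end. Thus tensoring with $\mathcal S$ shortens $\D$ by at most one, and shifts it by a half-integer.

Now $\tau'$ is a subquotient of some $\mathfrak s(\D)\times V_1$ with $\D$ of length $\ell(\tau')>j$. So $\mathcal S^{\otimes j}\otimes\tau'$ has a finite filtration by subquotients of representations $\mathfrak s(\D')\times V'$, where $\D'$ is a non-empty part of a half-integral shift of $\D$. After the twist, each of these pieces is annihilated by some $f_\rho$ with $\rho\in Y$. The product of these elements annihilates $\tau\otimes\tau'$.
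\end{proof}

\begin{proposition}\label{half}
Let $U$ be the restriction to $S_n$ of a representation of $S_{n+c}$ of Arthur type, or the tensor product of two representations of $S_n$ of Arthur type. Then every representation in the support of $U$ is half-integral.
\end{proposition}

\begin{proof}
Consider $U=\pi\otimes\pi'$, and let $\V$ be the algebraic tensor product of the spaces of smooth vectors. Let $X$ be the set of all $\nu^{i/2}\chi\rho$, where $i\in\Z$, $\chi$ is a character of $GL(1)$ in one of $X(\pi),X(\pi')$, and $\rho$ is in the other. This set is saturated, and its exponents are half-integers by (A2).

By (J2), for large $j$ the expression \eqref{coef} is a linear form evaluated at $a_m^j$ applied to the image of $\bar v$ under the natural map
$$s_{(m)}(\V)\longrightarrow J=\delta_m^{1/2}\otimes s_{(m)}(\pi)\otimes s_{(m)}(\pi').$$
Write $J=J_+\oplus J_-$, where the eigenvalues of $a_m$ have absolute value $>1$ on $J_+$, and $\le1$ on $J_-$. As a representation of $GL(m)$, $J_+$ is glued from finitely many multiples of representations $\delta_m^{1/2}\otimes\tau\otimes\tau'$ with $2g(\tau)+2g(\tau')>m(N-m)$. By Corollary \ref{sum}, these satisfy $\ell(\tau)+\ell(\tau')>m$. By Lemma \ref{gl}, some $f\in\Phi_X$ annihilates $J_+$. The powers of $a_m$ grow at most polynomially on each vector of $J_-$. So Proposition \ref{key} applies.

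In the case of restriction we use Theorem \ref{local} instead. In both cases, for almost all $\s$ the segments in the Langlands parameter of $\s$ have half-integral exponents. Tempered representations are half-integral by (A1) and (A2). Hence almost all $\s$ are half-integral. Since the cuspidal support depends continuously on $\s$, this holds on the whole support.
\end{proof}

\section{Unramified representations}

Let $\pi_\bd$ be the unramified representation with the real Satake parameter $e(\bd)$. It lies in the packet of type $\bd$ whose parameter is trivial on $W_F$ and on the first $SL(2,\C)$. Let $\mathcal C^+$ be the cone $x_1\ge\dots\ge x_n\ge0$. We take the real parts of Satake parameters in $\mathcal C^+$.

Consider the two cases
\begin{align*}
U&=\pi_\bd|_{S_n},& y&=(e(\bd)_1-c,\dots,e(\bd)_n-c)\quad(\pi_\bd\text{ a representation of }S_{n+c}),\\
U&=\pi_\bd\otimes\pi_{\bd'},& y&=e(\bd)+e(\bd')-\varrho.
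\end{align*}
Let $y^+$ be the point of $\mathcal C^+$ nearest to $y$. It is rational, and
\begin{equation}\label{proj}
\langle y,\lambda\rangle\le\langle y^+,\lambda\rangle\quad(\lambda\in\mathcal C^+),\qquad\langle y,y^+\rangle=|y^+|^2.
\end{equation}

\begin{lemma}\label{unr}
The support of $U$ contains an unramified representation whose Satake parameter has real part $y^+$.
\end{lemma}

\begin{proof}
Let $K$ be the standard hyperspecial subgroup, and $\varphi_s$ the spherical function with parameter $s$. We use the standard estimates (\cite{Mac}). One has $|\varphi_s|\le\varphi_{\mathrm{Re}\,s}$. For $x\in\mathcal C^+$ and dominant coweights $\lambda$,
$$C^{-1}q^{\langle x-\varrho,\lambda\rangle}\le\varphi_x(\lambda(\varpi))\le C(1+|\lambda|)^dq^{\langle x-\varrho,\lambda\rangle},$$
where the upper bound is uniform in $x$. Also, any fixed two-sided translate of $\varphi_x$ is $O(\varphi_x)$.

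Let $\Phi$ be the restriction of $\varphi_{e(\bd)}$ to $S_n$ in the first case, and $\varphi_{e(\bd)}\varphi_{e(\bd')}$ in the second. It is a diagonal matrix coefficient of a $K$-fixed vector of $U$. It satisfies the two-sided estimate above with $y$ in place of $x$. All the matrix coefficients of a dense subspace of $U$ are $O(\Phi)$.

Let $f\ge0$ be in the spherical Hecke algebra. By \eqref{proj}, $\Phi$ is bounded by $\varphi_{y^+}$ times a polynomial in $|\lambda|$. So for $v$ in the dense subspace,
$$\langle U(f^**f)^jv,v\rangle\le C_v(1+j)^d\Big(\int f\varphi_{y^+}\Big)^{2j}.$$
Hence $\|U(f)\|\le\int f\varphi_{y^+}$.

Let $\s$ be an unramified representation in the support, with parameter $s$ and $x=\mathrm{Re}\,s$. Taking for $f$ the characteristic functions of double cosets, we get $|\varphi_s|\le\varphi_{y^+}$. So all the smooth matrix coefficients of $\s$ are $O(\varphi_{y^+})$. Now $\s$ embeds in a principal series with real exponent $-x$, and Casselman's asymptotics give $\langle x,\lambda\rangle\le\langle y^+,\lambda\rangle$ for all $\lambda\in\mathcal C^+$. In particular $|x|^2\le\langle x,y^+\rangle$.

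On the other hand, $\Phi$ is an average of the functions $\varphi_s$ over the unramified part of the support, which is compact. Evaluate at $\lambda(\varpi)$ for large integral multiples $\lambda$ of $y^+$. We find a $\s$ with $\langle x,y^+\rangle\ge\langle y,y^+\rangle=|y^+|^2$. For this $\s$,
$$|x-y^+|^2=|x|^2-2\langle x,y^+\rangle+|y^+|^2\le0.\qedhere$$
\end{proof}

\section{Automorphic duals}

Put $\vartheta=\frac12-\frac1{N^2+1}$. Let $\A^+(\bd)$ be the set of the irreducible unitarizable subquotients of the representations
\begin{equation}\label{plus}
\nu^{x_1}u(\theta_1)\times\dots\times\nu^{x_r}u(\theta_r)\rtimes\pi_0,\qquad\pi_0\in\Pi_{\psi_0},\quad|x_i|\le\vartheta,
\end{equation}
where $\psi_0\oplus\bigoplus_i(\theta_i\oplus\tilde\theta_i)$ is an Arthur parameter of type $\bd$.

\begin{lemma}\label{closed}
The set $\A^+(\bd)$ is closed in the unitary dual. Its half-integral members lie in $\A(\bd)$.
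\end{lemma}

\begin{proof}
Let $\s_j\to\s$ with $\s_j\in\A^+(\bd)$. We may assume that all $\s_j$ lie in the Bernstein component of $\s$. By (A1) we may also assume that all the summands of each $\psi_0$ are self-dual. By (A2) there are then finitely many possibilities for $\psi_0$ and $\pi_0$, and for the $\theta_i$ up to unitary unramified twists. Pass to a subsequence along which these data are fixed, and the twists and the $x_i$ converge. Then $\s$ is a subquotient of the limit of the induced representations (\cite{T2}), which is again of the form \eqref{plus}.

If a subquotient of \eqref{plus} is half-integral, then all $x_i\in\frac12\Z$. So they vanish, and (A1) applies.
\end{proof}

Fix a totally real number field $k$ of even degree with a place $v$ such that $k_v\cong F$, and fix another finite place $w$. For a group $\bG$ over $k$ write $[\bG]=\bG(k)\backslash\bG(\AA)$. Let $\Aut(\bG)$ be the support of $L^2([\bG])$ as a representation of $\bG(k_v)\times\bG(k_w)$. Let $\bS_n$ be the split group of our series over $k$.

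\begin{lemma}\label{upper}
If $\s\otimes\s_w\in\Aut(\bS_n)$, then there is a partition $\bd$ such that $\s\in\A^+(\bd)$ and $\s_w\in\A^+(\bd)$.
\end{lemma}

\begin{proof}
By Langlands' spectral decomposition, $L^2([\bS_n])$ is a direct integral of representations unitarily induced from the discrete spectra of Levi subgroups. By \cite{MW2} and Theorem 1.5.2 of \cite{Ar}, each of them has a parameter $\boxplus_i\tau_i[b_i]$, with $\tau_i$ unitary cuspidal representations of general linear groups. The local components of the $\tau_i$ are induced from square integrable representations twisted by $\nu^x$ with $|x|\le\vartheta$ (\cite{MS}). So the constituents at $v$ and at $w$ lie in $\A^+(\bd)$, for the partition $\bd$ defined by the global parameter. There are finitely many $\bd$, so Lemma \ref{closed} completes the proof.
\end{proof}

\begin{lemma}\label{glob}
Let $\pi\in\A(\bd)$ be a representation of $\bS_n(k_v)$, and take $\pi_\bd$ at the place $w$. Then $\pi\otimes\pi_\bd\in\Aut(\bS_n)$.
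\end{lemma}

\begin{proof}
Let $\pi\in\Pi_{\psi_v}$. Write $\psi_v=\bigoplus_b\phi_{b,v}\boxtimes[b]$, where $[b]$ is the $b$-dimensional irreducible representation of the second $SL(2,\C)$. Each $\phi_{b,v}$ is tempered and self-dual, of dimension $n_b$ say, with a sign determined by the parity of $b$. Let $\phi_{b,w}$ be the trivial representation of dimension $n_b$.

At a third finite place $u$, let $\phi_{b,u}$ be a sum of distinct irreducible two-dimensional representations of $W_{k_u}$ of the same sign, together with a character of order at most two if $n_b$ is odd. In the symplectic series some odd $b_0$ has odd $n_{b_0}$. We choose the character for $b_0$ so that $\psi_u=\bigoplus_b\phi_{b,u}\boxtimes[b]$ has determinant one. Put $\mathcal P=\{v,w,u\}$.

For each $b$ of orthogonal sign, choose a global character $\eta_b$ of order at most two, equal to $\det\phi_{b,x}$ at $x\in\mathcal P$. If $n_b$ is even, we require it to be $\mathrm{sgn}^{n_b/2}$ at the real places. In the symplectic series we define $\eta_{b_0}$ by $\prod_b\eta_b=1$, which is compatible with the local conditions. For $b$ of symplectic sign put $\eta_b=1$.

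Let $\bG_b$ be a form of $SO(n_b+1)$ if the sign is symplectic. If the sign is orthogonal, let it be a form of $Sp(n_b-1)$ for odd $n_b$, and of $SO(n_b)$ with discriminant $\eta_b$ for even $n_b$. Since $[k:\mathbb Q]$ is even, we can take $\bG_b$ compact at all the real places and quasi-split at all the finite ones. For $x\in\mathcal P$, the representation $\phi_{b,x}$, twisted by $\eta_b$ if $n_b$ is odd, is a tempered parameter of $\bG_b(k_x)$. Choose a member of its packet. At the real places choose finite-dimensional representations whose infinitesimal characters, written in the standard representation of the dual group, have entries differing from each other by at least $2$.

The regular representation of the product of these local groups is weakly contained in $L^2([\bG_b])$. Indeed, a compact subset of that product, multiplied by a sufficiently small compact open subgroup at the other places, injects into $[\bG_b]$. So there is a sequence of automorphic representations of $\bG_b$ with the chosen components at infinity, whose components at $\mathcal P$ converge to the chosen ones.

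By Theorem 4.0.1 of \cite{Ta2}, these automorphic representations have Arthur parameters $\boxplus_i\tau_i[b_i]$, compatible with their infinitesimal characters and with the local packets. Our choice at infinity forces all $b_i=1$, and makes each $\tau_i$ regular algebraic up to a twist. Since the $\tau_i$ are self-dual, they are tempered at all the finite places (\cite{Car}; \cite{BG}, Theorem 2.1.1).

Twist back by $\eta_b$ if $n_b$ is odd. We get a sequence $\tau_b^{(j)}$ of sums of distinct self-dual cuspidal representations of the required sign. By Harish-Chandra's description of the tempered dual (\cite{W}), we may pass to a subsequence along which the local parameter of $\tau^{(j)}_b$ at $x\in\mathcal P$ is obtained from $\phi_{b,x}$ by replacing some fixed pairs of summands $\phi\oplus\tilde\phi$ by $\chi_j\phi\oplus\chi_j^{-1}\tilde\phi$. Here the $\chi_j$ are unitary unramified characters tending to $1$. At $u$ there are no such pairs.

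Now $\psi^{(j)}=\boxplus_b\tau_b^{(j)}[b]$ is a discrete parameter of $\bS_n$. Its localization at $u$ is $\psi_u$, which is multiplicity free. So its component group injects into $\mathcal S_{\psi_u}$. By (A4), any choice of members of the local packets away from $u$, unramified almost everywhere, can be completed at $u$ so that the sign condition of Theorem 1.5.2 of \cite{Ar} holds. Therefore
$$\Pi_{\psi_v^{(j)}}\otimes\Pi_{\psi_w^{(j)}}\subset\Aut(\bS_n).$$
By (A1), $\pi\otimes\pi_\bd$ is a constituent of a unitarily induced representation which is the limit of induced representations with constituents in these sets. The matrix coefficients depend continuously on the characters $\chi_j$, and $\Aut(\bS_n)$ is closed. The lemma follows.
\end{proof}

The next lemma is the restriction principle of \cite{BS} and \cite{CU}. We include a proof, since our groups need not be simply connected.

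\begin{lemma}\label{bs}
Let $\bH\subset\bG$ be $\bS_n\subset\bS_{n+c}$, or the diagonal $\bS_n\subset\bS_n\times\bS_n$. The restriction of any member of $\Aut(\bG)$ to $\bH(k_v)\times\bH(k_w)$ has support in $\Aut(\bH)$.
\end{lemma}

\begin{proof}
Let $f\in C_c(\bH(k_v)\times\bH(k_w))$, and let $C$ be the norm of $R(f)$ on $L^2([\bH])$. We must show that its norm on $L^2([\bG])$ is at most $C$. Let $\AA'$ be the ring of adeles away from $v$, $w$ and infinity. Take $\phi\in C_c([\bG])$ invariant under a compact open subgroup $K\subset\bG(\AA')$, and put $\Psi=C^2|\phi|^2-|R(f)\phi|^2$. For each $g\in\bG(\AA')$ we have $\int_{[\bH]}\Psi(xg)\,dx\ge0$.

Let $\mathcal D$ be the closed convex hull of the functions $e_KR(g)\Psi$, $g\in\bG(\AA')$, for uniform convergence on compact sets. It is bounded and equicontinuous, hence compact. Its members have non-negative integrals over $[\bH]$, and the same integral over $[\bG]$ as $\Psi$.

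Let $\Psi_0\in\mathcal D$ be the unique element of smallest $L^2$-norm. Each $e_KR(g)$ preserves $\mathcal D$ and does not increase the norm. So $e_KR(g)\Psi_0=\Psi_0$, and the equality of norms gives $R(g)\Psi_0=\Psi_0$. By weak approximation, $\bG(k)\bG(\AA')$ is dense in $\bG(\AA)$. Hence $\Psi_0$ is a constant, and this constant is non-negative. Thus $\int_{[\bG]}\Psi\ge0$, as required.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
We treat (1) and (3) together. Let $U_v$ be $\pi|_{S_n}$, resp.\ $\pi\otimes\pi'$. Let $U_w$ be the representation $\pi_\bd|_{\bS_n(k_w)}$, resp.\ $\pi_\bd\otimes\pi_{\bd'}$. By Lemma \ref{unr}, the support of $U_w$ contains an unramified $\s_w$ whose Satake parameter has real part $y^+$.

Let $\s$ be any representation in the support of $U_v$. Lemmas \ref{glob} and \ref{bs} give
$$\s\otimes\s_w\in\Aut(\bS_n).$$
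By Lemma \ref{upper}, $\s$ and $\s_w$ lie in $\A^+(\bd'')$ for one and the same partition $\bd''$. By Proposition \ref{half}, applied over $k_v$ and over $k_w$, both are half-integral. So both lie in $\A(\bd'')$, by Lemma \ref{closed}. Now (A3), applied to $\s_w$, gives
$$e(\bd'')=y^+.$$
In particular $\bd''$ does not depend on $\s$. This proves (3).

In case (1), the coordinates of $y^+$ are $\max(e(\bd)_i-c,0)$, $1\le i\le n$. The sum of the numbers $b-2c$ over the parts $b>2c$ of $\bd$ is at most $N_n$, so $e(\bd)$ has at most $n$ coordinates greater than $c$. Thus a part $b>2c+1$ of $\bd$ gives exactly the positive coordinates belonging to a part $b-2c$, and the other parts give none. This proves (1).

For (2) we use Lemma \ref{indres}. By (A1), the constituents of $\tau\rtimes\pi$ are of Arthur type, and their type is $\bd$ with $4c$ parts equal to $1$ added. We apply (1) to them.
\end{proof}

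\section{Question of parameters}

Theorem \ref{main} determines the type of the representations in the support. We have not determined their whole Arthur parameters, nor the multiplicities or the spectral measure. The relevance condition of \cite{GGP} suggests the following

\medskip
\noindent{\bf Question of parameters:} {\it Let $\pi\in\Pi_\psi$ be a representation of $S_{n+c}$, where $\psi=\bigoplus_b\phi_b\boxtimes[b]$. Does each representation in the support of $\pi|_{S_n}$ lie in a packet with a parameter
$$\bigoplus_{b>2c}\phi_b\boxtimes[b-2c]\ \oplus\ \phi\boxtimes[1],$$
where $\phi$ is tempered?}
\medskip

Theorems \ref{main} and \ref{local} are consistent with a positive answer.

Clozel's prediction also makes sense for an arbitrary homomorphism of reductive groups, and we have not proved it in that generality. The global part of our argument depends little on the embedding. Proposition \ref{key}, however, applies only when the non-tempered exponents are confined to finitely many cuspidal lines. New ideas are needed when they move in continuous families.

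\end{document}
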